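\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb, amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand\bZ{{\mathbb{Z}}}
\newcommand\bQ{{\mathbb{Q}}}
\newcommand\bR{{\mathbb{R}}}
\newcommand\bC{{\mathbb{C}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\eps{\epsilon}
\newcommand\lam{\lambda}
\newcommand\Lam{\Lambda}

\DeclareMathOperator{\rank}{rank}

\title[Growth exponents of multilinear equations]{Growth exponents, multilinear equations, and permanents of integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We show that an arbitrary system of multilinear equations, of any degree and with any singularities, has $T^{\gamma+o(1)}$ integer solutions of size at most $T$, where $\gamma$ is an integer. For boxes with sides $T^{u_1},\ldots,T^{u_d}$ there is an asymptotic formula with a power saving, unless $u$ lies on one of finitely many rational hyperplanes. As applications, we count the solutions of general multilinear systems in the optimal range for the number of variables, and we find the growth exponent for integer matrices with zero permanent.
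\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $x=(x_1,\ldots,x_d)$ be a list of $n=n_1+\ldots+n_d$ variables, divided into blocks $x_i$ of length $n_i$. A {\it multilinear system} consists of non-constant polynomials $F_1,\ldots,F_R\in\bZ[x]$ such that, for all $i$ and $j$, either $F_j$ does not involve $x_i$, or $F_j$ is homogeneous of degree one in $x_i$. Let $X\subset\bC^n$ be its zero set. Writing $|\cdot|$ for the maximum norm, put
$$
N(T_1,\ldots,T_d)=\#\{x\in X\cap\bZ^n : |x_i|\le T_i\text{ for all }i\},\qquad N(T)=N(T,\ldots,T).
$$
Our main result is:

\begin{theorem}\label{thmInt}
For every multilinear system there is an integer $\gamma$ such that
$$
N(T)=T^{\gamma+o(1)}\quad\text{as }T\to\infty.
$$
\end{theorem}

We call $\gamma$ the growth exponent of the system. For a general affine variety it is not known whether $\log N(T)/\log T$ converges, and the parabola shows that a limit need not be an integer. Multilinear systems describe singular matrices, commuting tuples of matrices, complexes, and orthogonal representations of graphs, among other things. Their zero sets are often reducible and very singular.

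Most earlier results assume that the singular locus is small. For $R$ forms of degree $d$, Birch \cite{Bi} needs its codimension to exceed $(d-1)2^{d-1}R(R+1)$. Schindler \cite{Sc} adapted his method to bihomogeneous forms, and Blomer--Br\"udern \cite{BB} treated diagonal multihomogeneous equations. Conditions linear in $R$ were obtained by Rydin Myerson \cite{RM} for quadratic forms, see also the recent work of Kim--Yeon \cite{KY}, and by Hochfilzer \cite{Ho} in bidegrees $(1,1)$ and $(2,1)$.

Keil \cite{Ke} asked what can be proved about bilinear equations with no assumption on the singular locus, and gave an answer for two equations. Also in degree two, the decoupling theorem of Guo--Oh--Zhang--Zorin-Kranich \cite{GOZZ} yields upper bounds for all translation invariant quadratic systems. Some individual systems have been settled by special methods. Katznelson \cite{Ka} showed that the number of singular $m\times m$ matrices has order $T^{m^2-m}\log T$. The exponent for commuting pairs of matrices was conjectured by Browning--Sawin--Wang \cite{BSW} and established by Luo--Song--Zeng \cite{LSZ}. Theorem \ref{thmInt} places no restriction on the degrees, the number of equations, or the singularities.

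The theorem is a special case of a more precise statement, in which the blocks have different sizes.

\begin{theorem}\label{thmBox}
For every multilinear system there is a non-empty set $\cK\subset\prod_{i=1}^d\{0,\ldots,n_i\}$ such that the following hold for all $u\in\bR_{>0}^d$, with $h(u)=\max_{k\in\cK}k\cdot u$.

(a) One has $N(T^{u_1},\ldots,T^{u_d})=T^{h(u)+o(1)}$.

(b) If the maximum is attained at only one $k\in\cK$, then for some $\delta>0$
$$
N(T^{u_1},\ldots,T^{u_d})=c_k\,T^{k\cdot u}\left(1+O(T^{-\delta})\right),
$$
where $c_k>0$ depends only on the system and on $k$.
\end{theorem}

No exponential sums are used. The argument runs as follows.
\begin{itemize}
\item When all blocks but one are fixed, the solutions form a lattice or the empty set. Hence $f(t)=\log N(e^{t_1},\ldots,e^{t_d})$ is, up to a bounded error, Lipschitz and convex in each variable separately.

\item We study the limits of $f$ at large scale, allowing the base point to move, in the spirit of coarse differentiation \cite{EFW}. The set $\cK$ consists of the slopes of those limits which are linear. These slopes are integer vectors, because they count successive minima. By Rademacher's theorem, every limit is bounded above by $h$.

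\item Suppose that $f$ is roughly linear on a large region. Then, for almost all solutions, the lattices above have a wide gap in their successive minima, a property related to freeness in the sense of Peyre \cite{Pe}. This forces $f$ to be linear up to an exponentially small error.

\item A limit which touches $h$ at a point where $h$ is locally linear agrees with $h$ on a whole cone, by a maximum principle. Together with the previous step, this shows that growth at the maximal rate, once it has occurred on a single long interval, continues forever. This gives the lower bound.
\end{itemize}

To compute the exponent one needs information on $\cK$. Write $x[i,v]$ for the point obtained from $x$ by replacing the block $x_i$ with $v$. Let $Y\subset \bC^n$ be Zariski closed and $k\in\bZ_{\ge0}^d$. A point $x\in Y\cap\bQ^n$ is a {\it $k$-point} of $Y$ if for each $i$ there is a linear subspace $K_i\subset\bC^{n_i}$, defined over $\bQ$, with
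$$
\dim K_i=k_i,\qquad x_i\in K_i,\qquad x[i,K_i]\subset Y.
$$
We say that $Y$ is {\it $k$-ruled} if it is non-empty and its $k$-points are Zariski dense in it.

\begin{theorem}\label{thmRuled}
The set $\cK$ in Theorem \ref{thmBox} can be chosen so that $X$ contains a $k$-ruled closed subset for every $k\in\cK$.
\end{theorem}

This leads to a theorem of Birch type. Let $R_i$ be the number of equations involving $x_i$, and let $J_i(x)$ be their $R_i\times n_i$ Jacobian matrix with respect to $x_i$. Put
$$
D=\sum_{j=1}^R\deg F_j=\sum_{i=1}^dR_i,\qquad \Delta=\{x\in X : \rank J_i(x)<R_i\text{ for some }i\}.
$$
The usual heuristic predicts the exponent $n-D$.

\begin{theorem}\label{thmBirch}
For every multilinear system,
$$
n-D\le\gamma\le\max(n-D,\dim\Delta).
$$
If $\dim\Delta<n-D$, then $N(T)=c\,T^{n-D}(1+O(T^{-\delta}))$ for some $c,\delta>0$.
\end{theorem}

\begin{theorem}\label{thmGeneral}
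Let $d\ge2$ and $n_1=\ldots=n_d=m$. Consider systems of $R$ forms, each of which is linear in every block. If the coefficients lie outside a certain proper Zariski closed set, then
$$
\gamma=\max\big(d(m-R),\,(d-1)m\big).
$$
If moreover $m>dR$, then $N(T)=c\,T^{d(m-R)}(1+O(T^{-\delta}))$ for some $c,\delta>0$.
\end{theorem}

The condition $m>dR$ cannot be relaxed. For $m<dR$ there are too many solutions with $x_1=0$, and for $m=d=2$, $R=1$ a logarithmic factor appears.

Theorem \ref{thmRuled} is also useful when $\Delta$ is large, as the following analog of Katznelson's exponent shows.

\begin{theorem}\label{thmPer}
Let $m\ge1$, and consider the $m\times m$ integer matrices with entries in $[-T,T]$.

(a) The number of those with permanent zero is $T^{m^2-m+o(1)}$.

(b) The number of those with permanent $w$ is at most $T^{m^2-m+o(1)}$, uniformly in $w\in\bZ$.

(c) Their permanents take $T^{m+o(1)}$ distinct values.
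\end{theorem}

For comparison, the dimension growth theorem \cite{Sa} bounds the exponent in (a) by $m^2-2$ for $m\ge2$.

Three things are not proved here. For an arbitrary system we have no procedure for computing $\gamma$, since the proof is by compactness. We do not determine the factor $T^{o(1)}$ when the maximum in Theorem \ref{thmBox} is attained more than once. We also do not identify the leading constants with products of local densities.

Section \ref{secTrans} contains the estimates coming from the geometry of numbers. Theorems \ref{thmInt} and \ref{thmBox} are proved in Section \ref{secLim}, and Theorem \ref{thmRuled} in Section \ref{secRuled}. Theorems \ref{thmBirch}--\ref{thmPer} are deduced in Section \ref{secCons}.

\section{Lattices and transverse sets}\label{secTrans}

In this section the implied constants depend only on $n$.

Let $\Lam$ be a subgroup of $\bZ^m$ of rank $r$, with $m\le n$. For $T>0$ put $\Lam(T)=\{v\in\Lam : |v|\le T\}$. Let $\mu_1\le\ldots\le\mu_r$ be the successive minima of $\Lam$, with the conventions $\mu_0=0$ and $\mu_j=\infty$ for $j>r$. By Minkowski's second theorem, $\Lam$ has a {\it reduced basis}, that is, a basis $b_1,\ldots,b_r$ with
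$$
|c_1b_1+\ldots+c_rb_r|\asymp\max_j|c_j|\mu_j\quad\text{for all }c\in\bR^r,
$$
see \cite[Chapters V and VIII]{Ca}. Consequently
\begin{equation}\label{eqCount}
\#\Lam(T)\asymp P(T),\qquad\text{where }P(T)=\prod_{j=1}^r\max(1,T/\mu_j).
\end{equation}
If exactly $j$ of the numbers $\mu_1,\ldots,\mu_r$ are at most $T$, then keeping only the first $j$ factors gives
\begin{equation}\label{eqSupp}
P(\rho T)\ge\rho^jP(T)\quad\text{for all }\rho>0.
\end{equation}

\begin{defn}
Let $0\le k\le m$ be an integer and $\lam\ge3$. We say that $\Lam$ is {\it $(k,\lam)$-regular at $T$} if $\mu_k\le T/\lam$ and $\mu_{k+1}>\lam T$.
\end{defn}

\begin{lemma}\label{lemLattice}
(i) Suppose that $\Lam$ is $(k,\lam)$-regular at $T$. Then the span $K$ of $\Lam(T)$ has dimension $k$, and
$$
\#\Lam(e^sT)=e^{ks}\,\#\Lam(T)\left(1+O(1/\lam)\right)\quad\text{for }|s|\le1.
$$
A polynomial of degree at most $q$ which is not identically zero on $K$ vanishes at $O(q\,\#\Lam(T)/\lam)$ points of $\Lam(T)$.

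(ii) Suppose that $\Lam$ is not $(k,\lam)$-regular at $T$. Then
$$
\#\Lam(T)\ll\lam^{-1}\left(\lam^{-2k}\,\#\Lam(\lam^2T)+\lam^{2k}\,\#\Lam(\lam^{-2}T)\right).
$$
\end{lemma}

\begin{proof}
(i) For $|s|\le1$ we have $\mu_k\le e^sT<\mu_{k+1}$. So the sets $\Lam(e^sT)$ all span the same real vector space $K$, of dimension $k$. The case $k=0$ is trivial. Otherwise the lattice $\Lam\cap K$ has successive minima $\mu_1,\ldots,\mu_k$, and hence a fundamental parallelepiped of diameter $O(T/\lam)$. Comparing volumes gives
$$
\#\Lam(e^sT)=A\,(e^sT)^k\left(1+O(1/\lam)\right),
$$
where $A$ is the volume of the unit ball of $K$ divided by the covolume of $\Lam\cap K$. This proves the formula for large $\lam$. For bounded $\lam$ it follows from (\ref{eqCount}).

In the coordinates of a reduced basis of $\Lam\cap K$, the set $\Lam(T)$ lies in a box which has $O(\#\Lam(T))$ integer points and whose sides have length $\gg\lam$. A non-zero polynomial of degree at most $q$ vanishes on a proportion $O(q/\lam)$ of such a box, by the Schwartz--Zippel lemma.

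(ii) By (\ref{eqCount}) it suffices to prove one of the inequalities
$$
P(\lam^2T)\ge\lam^{2k+1}P(T),\qquad P(\lam^{-2}T)\ge\lam^{-2k+1}P(T).
$$
Let $j$ be as in (\ref{eqSupp}). Then (\ref{eqSupp}) gives the first inequality if $j>k$, and the second if $j<k$. Suppose that $j=k$. If $\mu_{k+1}\le\lam T$, then
$$
P(\lam^2T)\ge\lam^{2k}P(T)\cdot\frac{\lam^2T}{\mu_{k+1}}\ge\lam^{2k+1}P(T).
$$
If not, then $\mu_k>T/\lam$ and $k\ge1$. Keeping the first $k-1$ factors gives
$$
P(\lam^{-2}T)\ge\lam^{-2k+2}P(T)\cdot\frac{\mu_k}{T}\ge\lam^{-2k+1}P(T),
$$
as required.
\end{proof}

The proof of Theorem \ref{thmBox} uses just one property of multilinear systems. We borrow its name from additive combinatorics \cite{BGM}.

\begin{defn}
A non-empty set $S\subset\bZ^{n_1}\times\ldots\times\bZ^{n_d}$ is {\it transverse} if for all $x\in S$ and all $i$ the set
$$
\Lam_i(x)=\{v\in\bZ^{n_i} : x[i,v]\in S\}
$$
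is a subgroup of $\bZ^{n_i}$.
\end{defn}

The integer solutions of a multilinear system form a transverse set. From now until the end of Section \ref{secLim}, $S$ is any transverse set. Replacing the blocks of a point by zero one at a time shows that $0\in S$. So we can define, for all $t\in\bR^d$,
$$
S(t)=\{x\in S : |x_i|\le e^{t_i}\text{ for all }i\},\qquad f(t)=\log\#S(t).
$$

Let $\eps_1,\ldots,\eps_d$ be the standard basis of $\bR^d$. We group the points of $S(t)$ into {\it $i$-fibers}, two points being in the same $i$-fiber if they differ only in the $i$-th block. Each $i$-fiber contains exactly one point with $x_i=0$. Thus, for all $s\in\bR$,
\begin{equation}\label{eqFib}
\#S(t+s\eps_i)=\sum_{x\in S(t),\ x_i=0}\#\Lam_i(x)(e^{t_i+s}),
\end{equation}
where the range of summation does not depend on $s$.

\begin{lemma}\label{lemf}
(i) For all $t,t'\in\bR^d$ one has $|f(t)-f(t')|\le n|t-t'|+O(1)$.

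(ii) For all $t$ and $i$, the function $s\mapsto f(t+s\eps_i)$ differs by $O(1)$ from a convex function.

(iii) For all $t$ and $i$ there is an integer $0\le j\le n_i$ such that
$$
f(t+s\eps_i)\ge f(t)+js-O(1)\quad\text{for all }s\in\bR.
$$
\end{lemma}

\begin{proof}
Insert (\ref{eqCount}) into (\ref{eqFib}). Each function $s\mapsto\log P(e^{t_i+s})$ is convex, with slopes between $0$ and $n_i$. This gives (i). It also gives (ii), since a sum of log-convex functions is log-convex.

For (iii), choose $j$ such that for a proportion at least $1/(n_i+1)$ of the points $x\in S(t)$, exactly $j$ successive minima of $\Lam_i(x)$ are at most $e^{t_i}$. Keep only the corresponding terms of (\ref{eqFib}), and apply (\ref{eqCount}) and (\ref{eqSupp}).
\end{proof}

The next proposition turns a crude estimate for $f$ into a very accurate one.

\begin{prop}\label{propRigid}
There is a constant $\ell_0\ge2$, depending only on $n$, with the following property. Let $\ell\ge\ell_0$, $t\in\bR^d$, $1\le i\le d$, and let $0\le k_i\le n_i$ be an integer. Assume that for both choices of sign
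\begin{equation}\label{eqHyp}
f(t\pm2\ell\eps_i)\le f(t)\pm2\ell k_i+\ell/2.
\end{equation}
Then:

(i) The lattice $\Lam_i(x)$ is $(k_i,e^\ell)$-regular at $e^{t_i}$ for all but a proportion $O(e^{-\ell/2})$ of the points $x\in S(t)$.

(ii) For $|s|\le1$ one has $f(t+s\eps_i)=f(t)+k_is+O(e^{-\ell/2})$.
\end{prop}

\begin{proof}
Sum Lemma \ref{lemLattice} (ii), with $\lam=e^\ell$, over the $i$-fibers whose lattice is not regular. By (\ref{eqFib}) and (\ref{eqHyp}), the number of points of $S(t)$ in these fibers is
$$
\ll e^{-\ell}\left(e^{-2\ell k_i}\#S(t+2\ell\eps_i)+e^{2\ell k_i}\#S(t-2\ell\eps_i)\right)\le2e^{-\ell/2}\#S(t).
$$
This is (i). Now let $|s|\le1$. By (\ref{eqCount}), each term of (\ref{eqFib}) is within a bounded factor of its value at $s=0$. So the irregular lattices contribute $O(e^{-\ell/2}\#S(t))$ to (\ref{eqFib}). Applying Lemma \ref{lemLattice} (i) to the regular ones, we find
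$$
\#S(t+s\eps_i)=e^{k_is}\,\#S(t)\left(1+O(e^{-\ell/2})\right).
$$
For $\ell_0$ large enough, (ii) follows by taking logarithms.
\end{proof}

For $k\in\prod_i\{0,\ldots,n_i\}$ we write
$$
g_k(t)=f(t)-k\cdot t.
$$

\begin{cor}\label{corRigid}
Let $p,q\in\bR^d$ and $\ell\ge\ell_0$. Assume that $|g_k(t)-g_k(t')|\le\ell/2$ for all $t,t'$ within distance $3\ell$ of the segment $[p,q]$. Then
$$
|g_k(q)-g_k(p)|\ll(1+|q-p|)\,e^{-\ell/2}.
$$
\end{cor}

\begin{proof}
Join $p$ to $q$ by $O(1+|q-p|)$ steps, each parallel to a coordinate axis and of length at most $1$, staying within distance $1$ of the segment. Since $2\ell+1\le3\ell$, the inequalities (\ref{eqHyp}) hold at the start of each step. Add up the estimates of Proposition \ref{propRigid} (ii).
\end{proof}

\section{Limits at large scale}\label{secLim}

For $a\in\bR^d$ and $L>0$, put
$$
f_{a,L}(t)=\frac{f(a+Lt)-f(a)}{L}.
$$

\begin{defn}\label{defK}
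A function $E:\bR^d\to\bR$ is a {\it limit of $f$} if $f_{a_\nu,L_\nu}\to E$ uniformly on compact sets, for some sequences $a_\nu\in\bR^d$ and $L_\nu\to\infty$. We denote by $\cK$ the set of $k\in\bR^d$ such that the linear function $t\mapsto k\cdot t$ is a limit of $f$.
\end{defn}

It is essential that no condition is imposed on the base points $a_\nu$.

\begin{lemma}\label{lemCompact}
Every sequence $f_{a_\nu,L_\nu}$ with $L_\nu\to\infty$ has a subsequence converging uniformly on compact sets. Every limit $E$ of $f$ is Lipschitz, is convex in each variable separately, and satisfies $E(0)=0$.
\end{lemma}

\begin{proof}
We have $f_{a,L}(0)=0$, and by Lemma \ref{lemf} (i),
$$
|f_{a,L}(t)-f_{a,L}(t')|\le n|t-t'|+O(1/L).
$$
Choose a subsequence converging at every point of $\bQ^d$. The displayed inequality shows that it converges uniformly on compact sets to a Lipschitz function. Separate convexity follows from Lemma \ref{lemf} (ii).
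\end{proof}

\begin{lemma}\label{lemK}
(i) The set $\cK$ is a non-empty subset of $\prod_i\{0,\ldots,n_i\}$.

(ii) Every limit $E$ of $f$ satisfies $E(t)\le h(t)$ for all $t\in\bR^d$, where $h(t)=\max_{k\in\cK}k\cdot t$.
\end{lemma}

\begin{proof}
Suppose that $f_{a_\nu,L_\nu}(t)\to k\cdot t$, and fix $i$. Along a subsequence, the integer $j$ given by Lemma \ref{lemf} (iii) at the point $a_\nu$ is constant. Passing to the limit gives $k_is\ge js$ for all $s\in\bR$. So $k_i=j$.

Now let $E=\lim f_{a_\nu,L_\nu}$ be any limit of $f$. Suppose that $E$ is differentiable at $p$. For fixed $\rho>0$,
$$
f_{a_\nu+L_\nu p,\,\rho L_\nu}(t)\longrightarrow\frac{E(p+\rho t)-E(p)}{\rho}
$$
uniformly on compact sets. As $\rho\to0$, the right-hand side tends to $\nabla E(p)\cdot t$, again uniformly on compact sets. Letting $\rho=\rho_\nu$ tend to zero slowly enough, we conclude that $\nabla E(p)\in\cK$.

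By Rademacher's theorem, $E$ is differentiable almost everywhere. Since limits exist, $\cK$ is non-empty. Moreover, if $\widetilde E$ is the convolution of $E$ with a smooth compactly supported probability density, then $\nabla\widetilde E$ takes values in the convex hull of $\cK$. Thus $\widetilde E(t)-\widetilde E(0)\le h(t)$. Shrinking the support of the density gives (ii).
\end{proof}

For $k\in\cK$ consider the open convex cone, possibly empty,
$$
C_k=\{t\in\bR^d : k\cdot t>k'\cdot t\text{ for all }k'\in\cK\setminus\{k\}\}.
$$
On $C_k$ we have $h(t)=k\cdot t$. The union of the cones $C_k$ contains the complement of finitely many rational hyperplanes, so it is dense.

\begin{lemma}\label{lemMax}
Let $E$ be a limit of $f$ and $k\in\cK$. If $E(u)\ge k\cdot u$ for some $u\in C_k$, then $E(t)=k\cdot t$ for all $t\in C_k$.
\end{lemma}

\begin{proof}
The function $G(t)=E(t)-k\cdot t$ is continuous and separately convex. By Lemma \ref{lemK} (ii), $G\le0$ on $C_k$, and so $G(u)=0$. Let $p\in C_k$ be a zero of $G$, and take an open cube in $C_k$ centered at $p$. A convex function on an open interval which attains its maximum is constant. Using this in one coordinate after another shows that $G$ vanishes on the cube. Hence the zeros of $G$ form a non-empty, open and closed subset of the connected set $C_k$.
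\end{proof}

We can now show that growth at the maximal rate persists.

\begin{prop}\label{propPersist}
Let $k\in\cK$ and $u\in C_k$. There is $L_0\ge1$ such that for all $a\in\bR^d$ and $L\ge L_0$, the inequality
\begin{equation}\label{eqSeed}
g_k(a+Lu)-g_k(a)\ge-L/L_0
\end{equation}
implies
\begin{equation}\label{eqNext}
|g_k(a+3Lu)-g_k(a+Lu)|\le1.
\end{equation}
\end{prop}

\begin{proof}
Suppose not. Then for every integer $\nu\ge1$ there are $a_\nu$ and $L_\nu\ge\nu$ for which (\ref{eqSeed}) holds with $L_0=\nu$, while (\ref{eqNext}) fails. By Lemma \ref{lemCompact} we may assume that $f_{a_\nu,L_\nu}$ converges to a limit $E$. From (\ref{eqSeed}) we get $E(u)\ge k\cdot u$. By Lemma \ref{lemMax}, $E(t)=k\cdot t$ on $C_k$. In other words,
$$
g_k(a_\nu+L_\nu t)-g_k(a_\nu)=o(L_\nu)
$$
uniformly for $t$ in compact subsets of $C_k$.

Choose $\tau>0$ such that the closed $3\tau$-neighborhood of the segment $[u,3u]$ lies in $C_k$. For large $\nu$, Corollary \ref{corRigid} applies with $\ell=\tau L_\nu$, $p=a_\nu+L_\nu u$, and $q=a_\nu+3L_\nu u$. It bounds the left-hand side of (\ref{eqNext}) by $O(L_\nu e^{-\tau L_\nu/2})$, which tends to zero. So (\ref{eqNext}) holds for large $\nu$, contrary to our choice.
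\end{proof}

\begin{theorem}\label{thmTrans}
Let $S$ be a transverse set.

(a) As $M\to\infty$, $f(Mt)/M$ tends to $h(t)$, uniformly for $t$ in compact sets.

(b) Let $k\in\cK$. There is a real number $b_k$ such that for every $u\in C_k$ one has, for some $\delta>0$,
$$
f(Mu)=Mk\cdot u+b_k+O(e^{-\delta M})\quad\text{as }M\to\infty.
$$
\end{theorem}

\begin{proof}
(a) Let $k\in\cK$ and $u\in C_k$, and take $L_0$ from Proposition \ref{propPersist}. By the definition of $\cK$, there is at least one pair $(a,L)$ with $L\ge L_0$ satisfying (\ref{eqSeed}). Fix it. The proposition gives (\ref{eqNext}). Since $1\le2L/L_0$, it follows that the pair $(a+Lu,2L)$ satisfies (\ref{eqSeed}) as well. By induction, with $M_j=(2^j-1)L$,
$$
|g_k(a+M_{j+1}u)-g_k(a+M_ju)|\le1\quad\text{for all }j\ge1.
$$
Summing, and using Lemma \ref{lemf} (i) to remove the fixed vector $a$, we obtain
\begin{equation}\label{eqRay}
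f(M_ju)=M_jk\cdot u+O(j)=M_jk\cdot u+o(M_j).
\end{equation}

Let $E$ be the limit of a convergent sequence $f_{0,L_\nu}$ with $L_\nu\to\infty$. Let $j(\nu)$ be the least $j$ with $M_j\ge L_\nu$. Along a subsequence, $M_{j(\nu)}/L_\nu$ tends to some $\theta\in[1,2]$. By (\ref{eqRay}), $E(\theta u)=k\cdot\theta u$. So $E=h$ on $C_k$ by Lemma \ref{lemMax}. This holds for every non-empty cone $C_k$, and these cones have dense union. Therefore $E=h$.

Thus $h$ is the only possible limit of $f_{0,M}$ as $M\to\infty$, and Lemma \ref{lemCompact} gives (a).

(b) Let $u,u'\in C_k$, and let $\Omega\subset C_k$ be the convex hull of $u$, $2u$, and $u'$. Choose $\tau>0$ such that the closed $3\tau$-neighborhood of $\Omega$ lies in $C_k$. By (a), $g_k(Mt)=o(M)$ uniformly on this neighborhood. For large $M$, Corollary \ref{corRigid} with $\ell=\tau M$ gives
\begin{equation}\label{eqCauchy}
|g_k(Mp)-g_k(Mq)|\ll Me^{-\tau M/2}\ll e^{-\tau M/3}\quad\text{for all }p,q\in\Omega.
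\end{equation}
In particular, $|g_k(M'u)-g_k(Mu)|\ll e^{-\tau M/3}$ whenever $M\le M'\le2M$. Summing over dyadic intervals shows that $g_k(Mu)$ tends to a finite limit, with error $O(e^{-\tau M/3})$. By (\ref{eqCauchy}), $g_k(Mu')$ has the same limit.
\end{proof}

\noindent{\it Proof of Theorems \ref{thmInt} and \ref{thmBox}.} Apply Theorem \ref{thmTrans} to $S=X\cap\bZ^n$ with $M=\log T$. This gives Theorem \ref{thmBox}, with $\cK$ as in Definition \ref{defK} and $c_k=e^{b_k}$. Taking $u=(1,\ldots,1)$ gives Theorem \ref{thmInt}, with
\begin{equation}\label{eqGamma}
\gamma=\max_{k\in\cK}\,(k_1+\ldots+k_d).
\end{equation}
This is an integer by Lemma \ref{lemK} (i). $\hfill\Box$

\section{Ruled subsets}\label{secRuled}

From now on $S=X\cap\bZ^n$ comes from a multilinear system, and $\cK$ is as in Definition \ref{defK}. Fix $k\in\cK$, together with sequences $a_\nu$ and $L_\nu\to\infty$ such that $f_{a_\nu,L_\nu}(t)\to k\cdot t$. We say that a property holds for {\it almost all solutions} if the proportion of points of $S(a_\nu)$ having it tends to $1$.

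\begin{lemma}\label{lemPeel}
Let $Y\subset X$ be Zariski closed. If almost all solutions lie in $Y$, then almost all solutions are $k$-points of $Y$.
\end{lemma}

\begin{proof}
It is enough to find the subspace $K_i$ for one index $i$ at a time. Since $f_{a_\nu,L_\nu}(\pm2\eps_i)\to\pm2k_i$, the inequalities (\ref{eqHyp}) hold for large $\nu$ with $t=a_\nu$ and $\ell=L_\nu$. By Proposition \ref{propRigid} (i), almost all solutions lie in an $i$-fiber whose lattice is $(k_i,e^{L_\nu})$-regular.

For $x$ in such a fiber, let $K_i$ be the complex span of the $i$-th blocks of the points of the fiber. It is defined over $\bQ$, contains $x_i$, and has dimension $k_i$ by Lemma \ref{lemLattice} (i). Call the fiber {\it bad} if $x[i,K_i]\not\subset Y$.

Fix finitely many polynomials defining $Y$. For each bad fiber, one of them does not vanish identically on $x[i,K_i]$. By the last assertion of Lemma \ref{lemLattice} (i), for large $\nu$ at most half of the points of each bad fiber lie in $Y$. So the bad fibers contain in total at most
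$$
2\,\#(S(a_\nu)\setminus Y)=o(\#S(a_\nu))
$$
points. Hence $x[i,K_i]\subset Y$ for almost all solutions $x$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmRuled}.} Put $Y_0=X$, and let $Y_{j+1}\subset Y_j$ be the Zariski closure of the set of $k$-points of $Y_j$. By Lemma \ref{lemPeel} and induction, each $Y_j$ contains almost all solutions, and in particular is non-empty. A descending chain of Zariski closed sets stabilizes, so $Y_{j+1}=Y_j$ for some $j$. This $Y_j$ is $k$-ruled. $\hfill\Box$

\begin{lemma}\label{lemDim}
Let $Y\subset X$ be $k$-ruled.

(i) One has $k_1+\ldots+k_d\le\dim Y$.

(ii) If $Y\not\subset\Delta$, then $k_i\le n_i-R_i$ for all $i$.
\end{lemma}

\begin{proof}
(i) The smooth locus of $Y$, with its reduced structure, is open and non-empty. So it contains a $k$-point $x$. The tangent space of $Y$ at $x$ contains $K_1\oplus\ldots\oplus K_d$.

(ii) Since $\Delta$ is closed, $Y$ has a $k$-point $x\notin\Delta$. The equations involving the $i$-th block are linear in it, so the inclusion $x[i,K_i]\subset X$ implies $K_i\subset\ker J_i(x)$. This kernel has dimension $n_i-R_i$.
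\end{proof}

\section{Consequences}\label{secCons}

We need the familiar fact that a multilinear map takes no value much more often than zero. Write $F=(F_1,\ldots,F_R)$.

\begin{lemma}\label{lemZero}
For every $w\in\bZ^R$, the number of $x\in\bZ^n$ with $|x|\le T$ and $F(x)=w$ is at most $N(2T)$. In particular, $\gamma\ge n-D$.
\end{lemma}

\begin{proof}
Fix $x_2,\ldots,x_d$, and subtract one admissible value of $x_1$, if there is one, from all the admissible values. This shows that the number of solutions does not decrease if we double the range of $x_1$ and replace $w_j$ by $0$ for each $F_j$ involving $x_1$. Do the same with $x_2,\ldots,x_d$ in turn. Every $F_j$ involves some block, so at the end $w$ has become $0$.

For $T\ge1$ the map $F$ takes $O(T^D)$ values on the box $|x|\le T$. So some value is taken $\gg T^{n-D}$ times.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmBirch}.} The lower bound is Lemma \ref{lemZero}. Put $k^0=(n_1-R_1,\ldots,n_d-R_d)$, so that $\sum_ik_i^0=n-D$. By Theorem \ref{thmRuled} and Lemma \ref{lemDim}, every $k\in\cK$ satisfies
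$$
k_i\le k_i^0\text{ for all }i,\qquad\text{or}\qquad k_1+\ldots+k_d\le\dim\Delta.
$$
With (\ref{eqGamma}), this gives the upper bound. If $\dim\Delta<n-D$, then $\gamma=n-D$, and $k^0$ is the only vector at which the maximum in (\ref{eqGamma}) can be attained. So Theorem \ref{thmBox} (b) applies with $u=(1,\ldots,1)$. $\hfill\Box$

\medskip
\noindent{\it Proof of Theorem \ref{thmGeneral}.} The solutions with $x_1=0$ give $\gamma\ge(d-1)m$. We have $n-D=d(m-R)$, which exceeds $(d-1)m$ exactly when $m>dR$. By Theorem \ref{thmBirch}, it is therefore enough to show that $\dim\Delta\le(d-1)m$ for general coefficients.

The set where some block vanishes has dimension $(d-1)m$. Let $A$ be the complex vector space of coefficients of $F$. Fix $i$ and a point $x$ with all blocks non-zero. The linear map $F\mapsto J_i(x)$ sends $A$ onto the space of $R\times m$ matrices. The condition $F(x)=0$ says that $J_i(x)x_i=0$, and has codimension $R$. When it holds, $J_i(x)$ induces a linear map $\bC^m/\bC x_i\to\bC^R$. The failure of this map to be surjective is a further condition of codimension $\max(0,m-R)$.

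So $x\in\Delta$ is a condition of codimension at least $m$ on $F$. The pairs $(F,x)$ with $x\in\Delta$ and all blocks non-zero thus form a set of dimension at most $\dim A+(d-1)m$. Its fiber over a general $F\in A$ has dimension at most $(d-1)m$. $\hfill\Box$

\medskip
\noindent{\it Proof of Theorem \ref{thmPer}.} Take the rows of the matrix as the blocks, so that $d=m$ and $X$ is the zero set of the permanent. Matrices with zero first row give $\gamma\ge m^2-m$. For the reverse inequality we expand subpermanents along a row, a device familiar from \cite{TV}.

For sets $I$ of rows and $C$ of columns with $\#I=\#C$, let $P_{I,C}$ be the permanent of the corresponding submatrix, with $P_{\emptyset,\emptyset}=1$. Let $k\in\cK$, and let $Y\subset X$ be $k$-ruled. Choose a minimal set $I$ of rows such that $P_{I,C}$ vanishes on $Y$ for every $C$ with $\#C=\#I$. The set of all rows has this property and the empty set does not, so $r=\#I$ satisfies $1\le r\le m$.

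Let $i\in I$. By minimality of $I$ and density of the $k$-points, there are a set $C$ of $r-1$ columns and a $k$-point $x$ of $Y$ with $P_{I\setminus\{i\},C}(x)\ne0$. For each column $j\notin C$, the linear form
$$
v\longmapsto P_{I,C\cup\{j\}}(x[i,v])=P_{I\setminus\{i\},C}(x)\,v_j+\big(\text{a linear form in the }v_l\text{ with }l\in C\big)
$$
vanishes on $K_i$. These $m-r+1$ forms are linearly independent, so $m-k_i\ge m-r+1$. Summing over $i\in I$, and using $k_i\le m$ for the other rows,
$$
k_1+\ldots+k_m\le m^2-r(m-r+1)\le m^2-m.
$$
By (\ref{eqGamma}), this proves (a).

Part (b) follows from (a) and Lemma \ref{lemZero}. There are $\asymp T^{m^2}$ matrices in all, so (b) shows that at least $T^{m-o(1)}$ values occur. Every value is an integer of size $O(T^m)$, which proves (c). $\hfill\Box$

\end{document}
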